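# Stable intersections of non-conformal Cantor sets: the Moreira–Yoccoz theorem in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let two smooth repellers in a $d$-dimensional manifold intersect, and let their singularity dimensions add up to more than $d$. We prove that an arbitrarily small smooth perturbation makes the intersection stable. No conformality, bunching or domination is assumed. This extends to every dimension the theorem by which Moreira and Yoccoz settled Palis's conjecture on differences of Cantor sets. It also shows that, in every dimension, the Hausdorff dimension of a generic repeller is the zero of the sub-additive pressure.

## 1. Introduction

Let $M$ be a $d$-dimensional Riemannian manifold and $\psi:M\to M$ a $C^r$ map, $2\le r\le\infty$. A compact set $K=\psi(K)$ is a *repeller* if:

- $\psi|_K$ is topologically transitive;
- $K=\bigcap_{n\ge0}\psi^{-n}U$ for some neighbourhood $U$ of $K$;
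- $|D\psi(x)v|\ge\lambda|v|$ on $K$, for some $\lambda>1$.

Regular Cantor sets are the main examples. Every map $C^1$-close to $\psi$ has a conjugate repeller near $K$, its *continuation*. We use the compact-open $C^r$ topology. Repellers $K,K'$ of $\psi,\psi'$ have *stable intersection* if their continuations intersect for all pairs of maps $C^2$-close to $(\psi,\psi')$.

Let $\mu$ be an ergodic measure on $K$ with entropy $h$ and Lyapunov exponents $0<\chi_1\le\dots\le\chi_d$. Its Lyapunov dimension is the largest number $k+\sigma$, with $k\in\{0,\dots,d-1\}$ and $0\le\sigma\le1$, such that $\chi_1+\dots+\chi_k+\sigma\chi_{k+1}\le h$. The *singularity dimension* $s(\psi)$ is the supremum of these numbers over $\mu$. Equivalently, it is the zero of the sub-additive singular value pressure. It is continuous in $\psi$ [CPZ], and by [FS]
$$\dim_HK\le\overline{\dim}_BK\le s(\psi).$$
For conformal repellers the three numbers agree.

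### Previous results

Palis conjectured that for generic regular Cantor sets in $\mathbb R$, the set $K-K'$ has measure zero or contains an interval. Moreira and Yoccoz [MY] proved this: among pairs with dimension sum greater than $1$, an open and dense set has translates with stable intersection. Araújo, Moreira and Zamudio Espinosa [AMZ] proved the analogue for conformal Cantor sets in the plane.

In higher dimensions, Asaoka [A] constructed examples of $C^1$-stable intersection. Nassiri and Zareh Bidaki [NZ] gave a criterion under a bunching condition, and further examples. Moreira and Silva [MS] obtained blenders by perturbing horseshoes of upper stable dimension greater than $1$. To my knowledge, density of stable intersections for general regular Cantor sets was open for every $d\ge2$.

It has also long been expected that $\dim_HK=s(\psi)$ generically. Li, Pan, Tong and Xu [LPTX] recently proved this for $d=2$ and all $r>1$. Their introduction surveys the earlier results for special families.

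### New results

**Theorem A.** *Let $d\ge1$ and $2\le r\le\infty$. If $K\cap K'\ne\emptyset$ and $s(\psi)+s(\psi')>d$, then every $C^r$ neighbourhood of $(\psi,\psi')$ contains a pair with stable intersection.*

The dimension hypothesis holds in particular if $\dim_HK+\dim_HK'>d$. When $M=\mathbb R^d$, call $t$ a *stable translation* if $K$ and $K'+t$ have stable intersection. Such a $t$ is an interior point of $K-K'$.

**Corollary B.** *In the open set of pairs in $\mathbb R^d$ with $s(\psi)+s(\psi')>d$, those with a stable translation form a $C^r$-open and dense subset. For a residual subset, the stable translations are dense in $K-K'$. If $s(\psi)+s(\psi')<d$, then $K-K'$ has measure zero.*

**Corollary C.** *In every dimension, and for $2\le r\le\infty$, a $C^r$-generic repeller satisfies $\dim_HK=\dim_BK=s(\psi)$.*

Thus the threshold $d$ is sharp. We make no claim when $s(\psi)+s(\psi')=d$. Our perturbations need not stay in the affine or the conformal class.

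### Method

The set $K\cap K'$ is a fibre of the map $(x,x')\mapsto x-x'$ on $K\times K'$. We follow the construction by which Balka, Darji and Elekes [BDE, Theorem 4.1 and Statement 4.3] produce points in every fibre over an open set. They translate very many pieces of a Cantor set independently. Each target then has many independent chances to be hit by a piece on which the construction can continue, and the failure probability beats a union bound over targets. A related probabilistic step appears earlier in [MY], from which we also take the idea of a recurrent set of configurations.

Smooth perturbations allow only tiny translations, so we use two rounds. The first supplies enough candidate pieces. It rests on a second moment estimate in the style of [JPS], repeated in many independent "colours". The colours replace the scale recurrence lemma of [MY]. The second round is the selection step of [BDE].

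Non-conformality is handled by following the bidegree components of a $d$-form. This takes the place of limit geometries, which need not exist here.

## 2. A first-return horseshoe

From now on smoothness enters only through a finite integer $R\ge2$ that specifies the given neighbourhood, and $r$ denotes a radius. Let $B$ be the closed unit ball of $\mathbb R^d$.

Given $\mu$ as above, let $\mathcal D$ be the set of matrices $\Delta O$, where $\Delta=\operatorname{diag}(e^{-\chi_i})$ and $O$ is orthogonal and commutes with $\Delta$. The next lemma is a variant of Katok's horseshoe construction; compare [CPZ, Theorem 5.1].

**Lemma 1.** *Let $h>0$ and $\varepsilon>0$, and let $V$ be an open set meeting $K$. There are a chart identifying a subset of $M$ with $B$, an integer $n$, and inverse branches $f_a:B\to\frac12B$ $(a\in\mathcal A)$ of $\psi^n$ with disjoint images, such that:*

(a) *$|\mathcal A|-2\ge e^{(h-\varepsilon)n}$;*

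(b) *each $Df_a(x)$ is a product of $n$ matrices at distance less than $\varepsilon$ from $\mathcal D$;*

(c) *$\psi^jf_a(B)\cap B=\emptyset$ for $0<j<n$;*

(d) *some $\psi^l$ has an inverse branch $\iota:B\to V$ with $\psi^j\iota(B)\cap B=\emptyset$ for $0\le j<l$.*

*All these sets can be taken arbitrarily close to $K$.*

*Proof.* We first arrange (a) and (b). After decreasing $\lambda$, inverse branches of $\psi$ near $K$ contract by $\lambda^{-1}$. We read derivatives in a finite atlas.

Apply the Oseledets–Pesin reduction theorem [KH, Supplement] to the natural extension $(\hat\psi,\hat\mu)$. It gives measurable coordinate changes $\mathsf C(\hat x)$, subexponential along orbits together with their inverses, in which $(D\psi)^{-1}$ is within $\varepsilon/2$ of $\mathcal D$. Combining this with the Brin–Katok local entropy formula [BK], choose $A_0,r_0>0$ and a set $E$ of positive measure on which:

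- $\|\mathsf C(\hat\psi^{-j}\hat x)^{\pm1}\|\le A_0\lambda^{j/3}$ for all $j\ge0$;
- the $(n,r_0)$-Bowen ball about the base point $x$ has measure at most $A_0e^{-(h-\varepsilon/4)n}$, for all $n$;
- $\mathsf C$ is as close as we wish to a fixed invertible matrix $\mathsf C_0$.

Take the chart $y\mapsto x_1+r\mathsf C_0y$ with $r$ small. Choose $x_1$ and shrink $E$, keeping its measure positive, so that its base points lie in $\frac14B$.

For infinitely many $n$ we have $\hat\mu(E\cap\hat\psi^{-n}E)\ge\hat\mu(E)^2/2$. For large such $n$, each point of this intersection gives an inverse branch $B\to\frac12B$ of $\psi^n$. At the $j$-th backward step its derivative, in the coordinates $\mathsf C$, differs from the derivative along the reference orbit by $O(r\lambda^{-j}\lambda^{2j/3})$. This gives (b).

Distinct branches have disjoint images, and each image lies in one of the above Bowen balls. So there are at least $e^{(h-\varepsilon/2)n}$ branches.

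To obtain (c) and (d), let $K_0$ be the attractor of these branches. Delete one branch, let $K_1$ be the attractor of the others, and put $K_2=\bigcup_{j<n}\psi^jK_1$. The entropy of $\psi^n$ on $K_2$ is smaller than on $K_0$, so $K_0\not\subset K_2$.

Let $p$ be the fixed point of a remaining branch $f_b$. Write $f_v$ for the composition along a word $v$, with the first letter outermost. The points $f_v(p)$ are dense in $K_0$, so some $x_0=f_v(p)$ lies outside $K_2$. It is not periodic, because its orbit ends in $K_2$. By transitivity and expansion, $\psi^ly=x_0$ for some $y\in V\cap K$ and $l\ge1$. The set
$$P=\Big(K_2\cup\{\psi^jf_b^i(x_0):i,j\ge0\}\cup\{\psi^jy:0\le j<l\}\Big)\setminus\{x_0\}$$
is compact, since the middle set accumulates only on the orbit of $p$.

Take a ball $B_1$ about $x_0$ of radius much smaller than $\operatorname{dist}(x_0,P)$, and then take $q$ large. Consider the branches $f_{vb^qub^q}|_{B_1}$, where $u$ runs over words of $q'$ undeleted letters. They map $B_1$ into the concentric ball of half the radius. Their intermediate images lie close to $P$, uniformly in $q'$, and so miss $B_1$. The same holds for the branch taking $x_0$ to $y$.

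For large $q'$ these new branches satisfy (a). Rescaling $B_1$ to $B$ preserves (b). ∎

### Parameters

Assume the hypotheses of Theorem A. Choose ergodic measures for $\psi$ and $\psi'$ whose Lyapunov dimensions exceed $k+\sigma$ and $k'+1-\sigma$ respectively, where $k+k'+1=d$ and $0<\sigma<1$. Primes always refer to $\psi'$. Put
$$S_i=\frac{\chi_1+\dots+\chi_i}{\chi_{k+1}},\qquad S_i'=\frac{\chi'_1+\dots+\chi'_i}{\chi'_{k'+1}}.$$
Then
$$h/\chi_{k+1}>S_k+\sigma,\qquad h'/\chi'_{k'+1}>S'_{k'}+1-\sigma.\tag{1}$$
Successive differences show that $S_i+S'_{d-i}$ is minimal at $i=k$ and $i=k+1$, where it equals $S_k+S'_{k'}+1$.

Fix a small $\theta>0$ with $1/\theta\in\mathbb N$. Apply Lemma 1 to both maps, with $\varepsilon=\theta^5$ and with $V$ a small neighbourhood of a point $x_*\in K\cap K'$. Finally, let $T$ be a large integer, and put
$$\ell=\theta^5T,\quad \rho=e^{-\theta^4T},\quad\tau=e^{-\theta T},\quad\delta=e^{-T^2},\quad\mathcal J=e^{-(S_k+S'_{k'}+1)T}.$$

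We use the following conventions.

- The constants $C,c>0$ are independent of both $\theta$ and $T$.
- The constants in $\lesssim$ and $O(\cdot)$ may depend on everything except $T$.
- $x\lessapprox y$ means $x\le\rho^{-C}y$ for large $T$, and $x\approx y$ means $x\lessapprox y\lessapprox x$.

Let $Z=B\times B$. Let $Z_r(z)$ be the product of the closed $r$-balls about the two coordinates of $z$.

## 3. States

Fix small $C^2$ neighbourhoods of the maps $f_a$ and $f'_a$, consisting of embeddings $B\to\frac34B$ that satisfy (b). An *admissible pair* is a map $G=(g,g'):Z\to Z$ whose coordinates are compositions, possibly empty, of maps from the respective neighbourhoods.

The *length* $|g|$ is $n\chi_{k+1}$ times the number of letters, and $|g'|$ is defined likewise. Put $|G|=|g|+|g'|$. Note that $\|Dg\|\le e^{-c|g|}$ and $\|(Dg)^{-1}\|\le e^{C|g|}$.

The $d$-forms on $\mathbb R^d\times\mathbb R^d$ split orthogonally as $\bigoplus_{i=0}^d\Lambda^i\otimes\Lambda^{d-i}$. Pull-back by $G$ preserves this splitting. Let $E_i\subset\Lambda^i$ be spanned by the forms $dx_I$ for which $\sum_{j\in I}\chi_j$ is minimal, and define $E_i'$ likewise. Let $\mathcal C_i\subset\Lambda^i\otimes\Lambda^{d-i}$ be the open cone of non-zero forms at angle less than $\pi/4$ from $E_i\otimes E'_{d-i}$.

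**Lemma 2.** *Let $P_i(z)$ be the restriction of $e^{S_i|g|+S'_{d-i}|g'|}DG(z)^*$ to $\Lambda^i\otimes\Lambda^{d-i}$. Then*
$$\|P_i\|+\operatorname{Lip}P_i\lesssim e^{C\varepsilon|G|},\qquad |P_i\eta|\gtrsim e^{-C\varepsilon|G|}|\eta|\quad(\eta\in\mathcal C_i).$$
*If $|G|$ is large and $\frac14\le|g|/|g'|\le4$, then $P_i\mathcal C_i\subset\mathcal C_i$.*

*Proof.* For $D\in\mathcal D$, the map $e^{\chi_1+\dots+\chi_i}D^*$ is an isometry of $E_i$ and contracts $E_i^\perp$ by $e^{-c}$. By (b), $e^{S_i|g|}Dg^*$ is a product of $C\varepsilon$-perturbations of such maps.

Push $E_i$ forward from the start of this product, and pull $E_i^\perp$ back from its end. By the usual invariance of cones, these subspaces stay within $C\varepsilon$ of $E_i$ and $E_i^\perp$. So the product has the form $U_1(D_1\oplus D_2)U_2$ with respect to $E_i\oplus E_i^\perp$, where
$$\|U_j-I\|\le C\varepsilon,\qquad\|D_1^{\pm1}\|\le e^{C\varepsilon|g|},\qquad\|D_2\|\le e^{-c|g|}.$$

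Tensoring with the corresponding formula for $g'$ gives every claim except the Lipschitz bound. For that bound, telescope over the $O(|G|)$ letters, and apply the norm bound on both sides of each difference. ∎

For a $C^2$ map $H:Z\to\mathbb R^d$, let $\xi=\sum_i\xi_i$ be the pull-back of the volume form, split as above. Then $|\xi|$ is the coarea Jacobian of $H$, and $\xi$ determines $\ker DH$. We call $\Gamma=H^{-1}(0)$ the *leaf* of $H$. We call $H$ a *state* if:

- **(S1)** $\xi_i(z)\in\mathcal C_i$ for all $i$ and $z$;
- **(S2)** $|\xi_i(y)-\xi_i(z)|\le\rho^{-1/2}|y-z|\,|\xi_i(z)|$ for all $i,y,z$;
- **(S3)** $U\cap\{H=H(z)\}$ is connected for every open Euclidean ball $U\subset Z$ with centre $z$ and radius at most $100\rho$.

On such a ball, (S2) makes the relative variation of $\xi$ tend to $0$ as $T\to\infty$. Lift rays from $\ker DH(z)$ to the level set. By (S3), this exhibits the whole level set in $U$ as a graph of slope $o(1)$ over a star-shaped domain. The domain contains the concentric ball of nine tenths of the radius. The same is true with $\rho^{-2/3}$ in place of $\rho^{-1/2}$.

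**Lemma 3.** *Let $H$ be a state and $G$ an admissible pair with both lengths at most $2T$. Then*
$$|(G^*\xi)_i(z)|=e^{-S_i|g|-S'_{d-i}|g'|\pm C\varepsilon T}\,|\xi_i(Gz)|.\tag{2}$$
*The map $H\circ G$ satisfies (S3), and satisfies (S2) with constant $\rho^{-2/3}$. If both lengths are at least $T/2$, then $H\circ G$ is a state.*

*Proof.* Lemma 2 gives (2). It also gives (S2) with constant $e^{C\varepsilon T}(1+\rho^{-1/2}\operatorname{Lip}G)$, which is at most $\rho^{-2/3}$. If both lengths are at least $T/2$, this constant is at most $\rho^{-1/2}$, and Lemma 2 gives (S1).

We prove (S3) by adding one letter in one coordinate at a time. Let $G_1$ be such a step, and suppose that the preceding composition $H_1$ satisfies (S3). A ball $U$ as in (S3) is mapped into the ball of the same radius about $G_1z$, and that ball lies in $Z$.

Let $y\in U\setminus\{z\}$ lie on the level set of $H_1G_1$ through $z$. By the graph description, $G_1y-G_1z$ makes angle $o(1)$ with $\ker DH_1(G_1z)$. The $C^2$ norm of $G_1$ and $\|(DG_1)^{-1}\|$ are $O(1)$. So $y-z$ makes angle $o(1)$ with $\ker D(H_1G_1)$ at $z$, and hence also at $y$.

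Therefore $|y-z|$ has no local minimum on the level set in $U$ other than $z$. It attains a minimum on every component, so there is only one component. ∎

Let $\beta_\kappa$ be the indicator of the $\kappa$-ball in $\mathbb R^d$, normalised to have integral $1$. Let $H$ be a state, or a composition as in Lemma 3. For $z\in\frac34Z$ and $r\le10\rho$, the coarea formula and the graph description give
$$\int_{Z_r(z)}\beta_\kappa(H)\lesssim\frac{r^d}{|\xi(z)|}\quad\text{for all }\kappa>0,\tag{3}$$
$$\liminf_{\kappa\to0}\int_{Z_r(z)}\beta_\kappa(H)\gtrsim\frac{r^d}{|\xi(z)|}\quad\text{if $\Gamma$ meets }Z_{r/2}(z).\tag{4}$$

### Balance

Reserve two letters, $0$ and $\star$, in each alphabet. Let $p,p'$ be the fixed points of $f_0,f_0'$. Put
$$z_0=(f_\star p,f'_\star p'),\qquad W=Z_\rho(z_0),\qquad aW=Z_{a\rho}(z_0).$$
Define $b(H)$ by
$$|\xi_{k+1}(z_0)|/|\xi_k(z_0)|=\rho^{-b(H)}.$$
A state is *balanced* if $|b(H)|\le2$.

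Write $DH=(D_1,D_2)$. By the Cauchy–Binet formula,
$$\sum_i|\xi_i|^2t^i=\det(tD_1D_1^{\mathsf T}+D_2D_2^{\mathsf T}).$$
This polynomial has only real roots. By Newton's inequalities, the sequence $|\xi_i|$ is log-concave. Hence
$$|b(H)|\le4\quad\Longrightarrow\quad|\xi_k|\approx|\xi_{k+1}|\approx|\xi(z_0)|\ \text{ on }W.\tag{5}$$

### An initial state

Use coordinates centred at $x_*$. We claim that there are a matrix $L$ arbitrarily close to $I$ and integers $q,q'$, independent of $T$, such that
$$H_0(x,x')=L\,\iota(f_0^qx)-\iota'(f_0'^{\,q'}x')\tag{6}$$
satisfies (S1).

The map $Df_0(p)^*$ on $\Lambda^i$ has an invariant splitting close to $E_i\oplus E_i^\perp$, in which the first summand dominates. Choose a non-zero $i$-vector $v$ annihilating the second summand. Choose a $(d-i)$-vector $v'$ in the same way for $f_0'$.

At $(p,p')$, the form of $L\iota-\iota'$ takes on $v\otimes v'$ the value $\pm(LD\iota)v\wedge(D\iota')v'$. This is a non-zero polynomial in $L$, because exterior powers are irreducible representations of $GL_d$. Choose $L$ so that it does not vanish for any $i$.

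Composing with long words of zeros of nearly equal lengths now brings every $\xi_i(p,p')$ into $\mathcal C_i$. So (S1) holds near $(p,p')$. Composing with another such pair, which maps $Z$ into that neighbourhood, proves the claim.

For large $T$, every map in a fixed $C^2$ neighbourhood of $H_0$, plus any constant, is then a balanced state.

## 4. Random moves

A *block* is the letter $\star$ followed by unreserved letters. On each side, all blocks have one common length $\ell+O(1)$. Put $m=\theta^{-5}$ and $m_0=\theta^{-3}$.

By (1) and Lemma 1(a), for small $\theta$ we can choose pairwise disjoint sets of blocks
$$\mathcal B(\gamma,j,i),\qquad 1\le\gamma\le T^7,\quad1\le j\le m,\quad1\le i\le\lceil e^{\theta\ell}\rceil,$$
and likewise $\mathcal B'(\gamma,j,i)$, with
$$|\mathcal B(\gamma,j,i)|\ge e^{(S_k+\sigma)\ell},\qquad|\mathcal B'(\gamma,j,i)|\ge e^{(S'_{k'}+1-\sigma)\ell}.\tag{7}$$

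We call $\gamma$ the *colour*. A *family* is a tuple $\phi=(\gamma,i_1,\dots,i_{m_0})$, and we set $i_j=1$ for $j>m_0$. Each colour has the same number $N\ge e^{\theta^3T}$ of families.

On each side fix a *head* $\star0\cdots0$ of length at most $C\theta^4T$ whose image has diameter at most $\rho^2$. A *move* of the family $\phi$ is a pair of words
$$(\text{head}\;u_1\cdots u_m,\ \ \text{head}'\;u_1'\cdots u_m'),\qquad u_j\in\mathcal B(\gamma,j,i_j),\quad u_j'\in\mathcal B'(\gamma,j,i_j),$$
with a fixed word of zeros of length $\theta^4T+O(1)$ appended on one side. Its *sign* is $+$ if the zeros are on the second side, and $-$ otherwise. There are $e^{O(T)}$ moves in all.

We also fix one *idle move* of each sign. It consists of two words $\star0\cdots0$ of length $T+O(1)$, with the same extra zeros appended on one side.

Give every block $u$, on either side, an independent vector $\omega_u$, uniform in the $\rho$-ball of $\mathbb R^d$. A move defines a map $F:Z\to Z$ by composition, with each block map $f_u$ replaced by $f_u+\omega_u$. For $\zeta\in Z_\tau(0)$ put $F_\zeta=F+\zeta$. A random $\zeta$ is always uniform on $Z_\tau(0)$.

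The pair $F_\zeta$ is admissible. Its image lies in $\frac12W$ and has diameter at most $e^{-cT}$, which is much smaller than $\tau$. For a state $H$ with $|b(H)|\le4$, formulas (2) and (5) give
$$|F_\zeta^*\xi|\approx\mathcal J|\xi(z_0)|,\qquad |b(H\circ F_\zeta)-b(H)\mp1|\le C\theta\tag{8}$$
for a move of sign $\pm$. So if $H$ is balanced, every move gives $|b|\le4$, and all moves of a suitable sign give a balanced state. The same holds for idle moves and for sufficiently small $C^2$ perturbations of moves.

**Lemma 4.** *Let $H$ be a state with $|b(H)|\le4$. Fix $\omega$, a move $F$, a point $z\in W$ and $r\le2\rho$. Then*
$$\mathbb P_\zeta\big(F_\zeta^{-1}\Gamma\text{ meets }Z_r(z)\big)\lessapprox\mathcal J(r/\tau)^d.$$
*The reverse inequality $\gtrapprox$ holds if $\operatorname{dist}(Fz_0,\Gamma)\le\tau/4$.*

*Proof.* Normalise $|\xi(z_0)|=1$, and put
$$I_\kappa(r,\zeta)=\int_{Z_r(z)}\beta_\kappa(H(Fy+\zeta))\,dy.$$
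Integrating first in $\zeta$ and using (3) gives $\mathbb EI_\kappa(2r,\zeta)\lesssim r^{2d}\tau^{-d}$. On the event in question, (4) and (8) give $\liminf I_\kappa(2r,\zeta)\gtrapprox r^d/\mathcal J$. Fatou's lemma gives the upper bound.

Under the distance assumption, $\Gamma$ meets $Z_{\tau/2}(Fy)$ for every $y$. So (4) gives $\liminf\mathbb EI_\kappa(r,\zeta)\gtrsim r^{2d}\tau^{-d}$. By (3) and (8), $I_\kappa(r,\zeta)\lessapprox r^d/\mathcal J$ for all $\zeta$. Off the event, $I_\kappa(r,\zeta)=0$ for small $\kappa$. Dominated convergence off the event gives the lower bound. ∎

For a closed set $\Gamma\subset Z$, let $Q_\phi(\Gamma,\zeta)$ be the proportion of moves $F$ of $\phi$ for which $F_\zeta^{-1}\Gamma$ meets $2W$.

**Lemma 5.** *For a fixed state $H$ with $|b(H)|\le4$, and fixed $\phi$ and $\zeta$,*
$$\mathbb E_\omega\, Q_\phi(\Gamma,\zeta)^2\lessapprox\mathcal J^2.$$

*Proof.* Normalise $|\xi(z_0)|=1$. It suffices to treat each sign separately. Let $F$ be a uniform random move of $\phi$ with that sign, and let $z$ be uniform in $4W$. By (4) and (8), the proportion in question is
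$$\lessapprox\mathcal J\liminf_{\kappa\to0}\mathbb E_{F,z}\,\beta_\kappa(HF_\zeta z).$$
Let $(\bar F,\bar z)$ be an independent copy of $(F,z)$, using the same $\omega$. By Fatou's lemma it suffices to prove, uniformly in $\kappa$, that
$$\mathbb E\big[\beta_\kappa(HF_\zeta z)\,\beta_\kappa(H\bar F_\zeta\bar z)\big]\lessapprox1.\tag{9}$$

Suppose the two moves share exactly $j$ initial blocks on the first side and exactly $j'$ on the second. By (7), this has probability at most
$$\pi_{j,j'}=\exp\big(-(S_k+\sigma)j\ell-(S'_{k'}+1-\sigma)j'\ell\big).$$
Fix two such moves. Let $G$ consist of the heads, the shared blocks and the translation $\zeta$. On a side where all blocks agree, include any appended zeros as well.

We can write $\bar F_\zeta\bar z=G(y+v)$ with $y\in\frac34Z$ and $v$ as follows. If $j<m$, the first coordinate of $v$ is $\omega_{\bar u_{j+1}}$. If $j=m$, it is the first coordinate of $\bar z-z_0$. The second coordinate is defined in the same way.

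The sets of blocks are disjoint, so $\bar u_{j+1}$ occurs neither in $F$ nor elsewhere in $\bar F$. Hence $v$ is independent of $(G,y,F_\zeta z)$. It has density $O(\rho^{-2d})$ and is supported in $Z_{4\rho}(0)$. By (3),
$$\mathbb E_v\,\beta_\kappa(HG(y+v))\lessapprox|G^*\xi(y)|^{-1}.$$
By (2) and (5),
$$|G^*\xi|\ge|(G^*\xi)_k|^{1-\sigma}\,|(G^*\xi)_{k+1}|^\sigma\gtrapprox\pi_{j,j'}.$$

The same argument, using the translations of the first blocks of $F$, gives $\mathbb E\beta_\kappa(HF_\zeta z)\lessapprox1$. So each of the $(m+1)^2$ pairs $(j,j')$ contributes $\lessapprox\pi_{j,j'}\cdot\pi_{j,j'}^{-1}=1$ to (9). ∎

## 5. A small set of targets

Two sets are *$\eta$-close on $U$* if every point of either set that lies in $U$ is within $\eta$ of the other set.

A state is *mature* if it equals $H_1\circ G$, where $H_1$ is a state and $G$ is an admissible pair such that:

- both lengths of $G$ lie in $[T^3/2,2T^3]$;
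- $G$ is $e^{-T^4}$-close in $C^1$ to a pair $G_0$ obtained by composing, along the same words, translates of the original letters by vectors of norm at most $\rho$.

**Lemma 6.** *There is a set $\mathcal N$ of at most $e^{O(T^6)}$ balanced states, independent of $\omega$, with the following property. If the leaf of a balanced mature state meets $W$, then it is $\delta^2$-close on $2W$ to the leaf of a member of $\mathcal N$.*

*Proof.* Let $\xi^1$ be the form of $H_1$, and let $\xi=G^*\xi^1$. Since $\operatorname{diam}G(Z)\le e^{-cT^3}$, Lemma 2 and (S2) give
$$|\xi_i(z)-DG(z)^*\xi_i^1(Gz_0)|\le e^{C\varepsilon T^3}\rho^{-1/2}e^{-cT^3}|\xi_i(z_0)|.$$
Put $\eta=\xi^1(Gz_0)/|\xi(z_0)|$, so that $|\eta|\le e^{CT^3}$. Then $\xi/|\xi(z_0)|$ is uniformly within $\delta^3$ of the field $z\mapsto DG_0(z)^*\eta$.

Such a field is specified by one of $e^{O(T^3)}$ pairs of words and by $O(T^3)$ real parameters. The size of the parameters, and the Lipschitz constant of the dependence on them, are $e^{O(T^3)}$.

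We can therefore divide the states in question into $e^{O(T^6)}$ classes with two properties. Within a class, the normalised forms agree up to $O(\delta^3)$, and the leaves contain points of $W$ within $\delta^3$ of each other.

Near $2W$, two leaves in one class are single graphs of slope $o(1)$ over a common plane. They are tangent to plane fields that are $O(\delta^3)$-close and $O(\rho^{-1/2})$-Lipschitz. Gronwall's inequality along rays of length $O(\rho)$ shows that the graphs are $O(\delta^3)$-close. Take one state from each class. ∎

## 6. The two rounds

For a closed set $\Gamma\subset Z$, put
$$X_\phi(\Gamma)=\tau^{-d}\cdot\big(\text{proportion of moves $F$ of $\phi$ with }\operatorname{dist}(Fz_0,\Gamma)\le\tau/8\big),$$
$$Y_\phi(\Gamma)=\mathcal J^{-2}\,\mathbb E_\zeta\, Q_\phi(\Gamma,\zeta)^2.$$

Let $A=\rho^{-C_*}$, where $C_*$ is large compared with the constants in Lemmas 4 and 5 and is independent of $\theta$. Say that $\phi$ *serves* $\Gamma$ if
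$$X_\phi(\Gamma)\ge A^{-1}\quad\text{and}\quad Y_\phi(\Gamma)\le A^5.$$
Call $\Gamma$ *good* if at least $\sqrt N$ families serve it. Goodness depends only on $\Gamma$ and $\omega$. A good set has a point in $\frac34W$.

**Proposition 7.** *There is a choice of $\omega$ such that, for every $H\in\mathcal N$ and every move $F$ with $\operatorname{dist}(Fz_0,\Gamma)\le\tau/4$,*
$$\mathbb P_\zeta\big(F_\zeta^{-1}\Gamma\text{ is good}\big)\gtrapprox\mathcal J\tau^{-d}.\tag{10}$$

*Proof.* Fix $H$ and the words of $F$. Condition on the translations $\omega_u$ of the colour of $F$. This determines the map $F$, and we may assume that the distance condition holds.

Put $\Gamma_\zeta=F_\zeta^{-1}\Gamma$. This is the leaf of a state with $|b|\le4$. By Lemma 4, it meets $W$ with probability $\approx\mathcal J\tau^{-d}$. Let $\nu$ be the law of $\zeta$ conditioned on this event.

For any $y\in\frac12W$, Lemma 4 with $r=\tau/16$ gives
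$$\nu\{\operatorname{dist}(y,\Gamma_\zeta)\le\tau/8\}\gtrapprox\tau^d.$$
Applied to the state $H\circ F_\zeta$, the same lemma gives $\mathbb E_{\zeta'}Q_\phi(\Gamma_\zeta,\zeta')\gtrapprox\mathcal JX_\phi(\Gamma_\zeta)$. Write $X=X_\phi(\Gamma_\zeta)$ and $Y=Y_\phi(\Gamma_\zeta)$. For every $\phi$, and all values of the remaining translations, we obtain
$$\mathbb E_\nu X\ge3/A,\qquad X^2\le AY.\tag{11}$$

Now take any other colour $\gamma$. Let $\langle\cdot\rangle$ denote the average over $\zeta\sim\nu$ and over families $\phi$ of colour $\gamma$. Neither $\nu$ nor the leaves $\Gamma_\zeta$ depend on the translations of colour $\gamma$. So Lemma 5 and Markov's inequality give $\langle Y\rangle\le A$ with probability at least $1/2$.

These events are independent for different $\gamma$. Hence one of them occurs, except with probability at most $2^{1-T^7}$.

For such a colour, (11) gives
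$$\langle X1_{Y>A^5}\rangle\le A^{-2}\langle Y\rangle\le A^{-1},\qquad\langle X^2\rangle\le A^2.$$
Hence $\langle X1_{\phi\text{ serves }\Gamma_\zeta}\rangle\ge A^{-1}$. By Cauchy–Schwarz, $\langle1_{\phi\text{ serves }\Gamma_\zeta}\rangle\ge A^{-4}$.

So with $\nu$-probability at least $A^{-4}/2$, the leaf $\Gamma_\zeta$ is served by at least $NA^{-4}/2$ families. This number exceeds $\sqrt N$ for small $\theta$, because $A=e^{C_*\theta^4T}$ and $N\ge e^{\theta^3T}$. Thus (10) holds for this $H$ and $F$.

The total failure probability, over all $H$ and $F$, is at most $e^{O(T^6)}2^{1-T^7}<1$. ∎

Fix this $\omega$. Give every family $\phi$ an independent uniform vector $\zeta_\phi\in Z_\tau(0)$. For a move $F$ of $\phi$, write $\widehat F=F+\zeta_\phi$.

**Proposition 8.** *With probability at least $1-\exp(-N^{1/4})$ the following holds. Whenever the leaf $\Gamma$ of a member of $\mathcal N$ is $2\delta$-close on $W$ to a good set, there is a move $F$ of each sign such that $\widehat F^{-1}\Gamma$ is good.*

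*Proof.* Fix such a leaf $\Gamma$, a corresponding good set $\Gamma^0$, and a sign. Let $\phi$ serve $\Gamma^0$. Let $V_\phi$ be the proportion of moves $F$ of $\phi$ with that sign for which $\widehat F^{-1}\Gamma$ is good. This random variable depends only on $\zeta_\phi$.

Changing the sign of a move changes $Fz_0$ by at most $e^{-cT}$. So a proportion at least $\tau^d/A$ of the moves with the given sign satisfy $\operatorname{dist}(Fz_0,\Gamma)\le\tau/4$. By (10),
$$\mathbb EV_\phi\gtrapprox\mathcal J.$$

If $\widehat F^{-1}\Gamma$ is good, then $\Gamma$ meets $\widehat F(W)$. The set $\widehat F(2W)$ contains the $e^{-CT}$-neighbourhood of $\widehat F(W)$, so it meets $\Gamma^0$. Therefore $V_\phi\le2Q_\phi(\Gamma^0,\zeta_\phi)$, and
$$\mathbb EV_\phi^2\le4A^5\mathcal J^2.$$

By Cauchy–Schwarz, $\mathbb P(V_\phi>0)\ge\rho^C$. There are at least $\sqrt N$ independent trials, so all fail with probability at most $\exp(-\rho^C\sqrt N)$. For small $\theta$ we have $\rho^{-C}\le N^{1/8}$. A union bound over $\mathcal N$ and the two signs finishes the proof. ∎

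## 7. Proof of Theorem A

We first realise the translations by a perturbation of the dynamics.

**Lemma 9.** *For all $\omega$ and $(\zeta_\phi)$ there are maps $\psi_*,\psi_*'$ whose inverse branches along every move $F$ equal $\widehat F$ on $Z$. The branches $\iota,\iota'$, and the branches along idle moves and words of zeros, are unchanged. As $T\to\infty$, these maps tend to $\psi,\psi'$ in $C^R$, uniformly in the translations.*

*Proof.* We treat $\psi$. Let $\Phi$ be a diffeomorphism close to the identity and supported inside $B$. By Lemma 1(c) and (d), the map $\psi\circ\Phi^{-1}$ has inverse branches $\Phi\circ f_a$ and $\iota$.

Call two words *unrelated* if neither is a prefix of the other. If $u,v$ are unrelated, then
$$\operatorname{dist}(f_uB,f_vB)\gtrsim e^{-C\min(|u|,|v|)}.$$
To see this, apply the iterate of $\psi$ that removes their common prefix.

Using bump functions at scale $e^{-C\ell}$, we can therefore find a smooth $\Phi_1$ such that:

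- for each block $u$, it is translation by $\omega_u$ on the $e^{-C\ell}$-neighbourhood of $f_uB$;
- if $v$ is unrelated to every block, it is the identity on the $e^{-C\ell}$-neighbourhood of $f_vB$;
- $\|\Phi_1-\mathrm{id}\|_{C^R}\lesssim\rho e^{CR\ell}$, which tends to $0$.

Consider a non-empty suffix of a move, of an idle move, or of a word of zeros. It either begins with a complete block or is unrelated to every block. Its image moves by only $O(\rho)$ when the letters $f_a$ are replaced by $\Phi_1f_a$, and $\rho$ is much smaller than $e^{-C\ell}$. Working from the last letter to the first, we see that $\Phi_1$ inserts exactly the translations $\omega_u$.

Repeat the construction with the letters $\Phi_1f_a$, and with the *labels* "head $u_1\cdots u_{m_0}$" in place of blocks. A label determines its family $\phi$, and we translate its image by the first coordinate of $\zeta_\phi$. Labels have length at most $2\theta^2T$, so the resulting $\Phi_2$ satisfies
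$$\|\Phi_2-\mathrm{id}\|_{C^R}\lesssim\tau e^{CR\theta^2T}\to0.$$
A move begins with its label. All the other suffixes above are unrelated to every label. So $\psi_*=\psi\circ(\Phi_2\Phi_1)^{-1}$ has the required properties. ∎

**Starting the recursion.** Compose the state (6) with $T^2$ idle moves, choosing the signs so that it stays balanced. Fix a move $F^0$, of some family $\phi_0$, whose sign also preserves balance.

Subtract a constant $t\in\mathbb R^d$ so that the leaf passes through $F^0z_0$. By (6), $|t|\le3\operatorname{diam}V$ in our coordinates. Call the resulting balanced mature state $H^{(0)}$. By Lemma 6, its leaf is $\delta^2$-close on $2W$ to the leaf $\Gamma^*$ of a member of $\mathcal N$.

By (10), the set $(F^0+\zeta_{\phi_0})^{-1}\Gamma^*$ is good with probability at least $e^{-CT}$. This exceeds $\exp(-N^{1/4})$. So we can fix $(\zeta_\phi)$ such that both this event and the conclusion of Proposition 8 hold. Let $\psi_*,\psi_*'$ be given by Lemma 9.

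**The neighbourhood.** Let $(\tilde\psi,\tilde\psi')$ be $C^2$-close to $(\psi_*,\psi_*')$. Let $\tilde F$ denote its pair of inverse branches along a move or idle move $F$. Let $\tilde H^{(0)}$ be defined like $H^{(0)}$ from its branches, with the same $L$ and $t$. We take the neighbourhood so small that:

- all its letters lie in the neighbourhoods fixed in Section 3;
- $\tilde H^{(0)}$ is a balanced state whose leaf is $2\delta^2$-close on $W$ to $\Gamma^*$;
- every composition of at most $T^2$ moves or idle moves is $e^{-T^4}$-close in $C^1$ to the corresponding composition for $(\psi_*,\psi_*')$.

This involves only finitely many words. By the last condition, composing $\tilde H^{(0)}$ with any number of maps $\tilde F$ gives a mature state: take $G$ to be the last $T^2$ moves, idle or not.

We use the following observation.

$(*)$ *If $\Gamma_1,\Gamma_2$ are $2\delta^2$-close on $W$, then $\tilde F^{-1}\Gamma_1$ and $\widehat F^{-1}\Gamma_2$ are $\delta$-close on $2W$.*

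Indeed, both maps send $Z$ into $W$, and they differ by at most $e^{-T^4}$. Each sends the $\delta$-ball about any $y\in2W$ onto a set containing the $e^{-CT}\delta$-ball about the image of $y$. Finally, $e^{-CT}\delta>3\delta^2$.

**The recursion.** We construct balanced states
$$\tilde H^{(j+1)}=\tilde H^{(j)}\circ\tilde F^j\qquad(j\ge0)$$
whose leaves are $\delta$-close on $2W$ to good sets. For $j=0$ this follows from the choice of $F^0$ and from $(*)$.

Suppose $\tilde H^{(j)}$ has been constructed, with $j\ge1$. It is balanced and mature, and its leaf meets $W$. By Lemma 6, that leaf is $\delta^2$-close on $2W$ to the leaf $\Gamma$ of a member of $\mathcal N$. So $\Gamma$ is $2\delta$-close on $W$ to a good set.

Proposition 8 gives a move $F^j$, of the sign that keeps $\tilde H^{(j)}$ balanced, for which $(\widehat F^j)^{-1}\Gamma$ is good. By $(*)$, the next leaf is $\delta$-close on $2W$ to this good set. This completes the induction.

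**Conclusion.** All the leaves are non-empty. The images of $B$ under the accumulated inverse branches, including $\tilde\iota$ and $\tilde\iota'$, are nested and shrink to points $x,x'$. The forward orbits of these points stay near $K$ and $K'$, so the points lie in the continuations. Since the leaves are non-empty,
$$Lx-t=x'.$$

Let $\Psi$ be a smooth diffeomorphism of $M$ that equals $x\mapsto Lx-t$ near $x_*$, obtained with a cutoff fixed before $V$ and $L$ were chosen. It is as $C^R$-close to the identity as we wish, if $V$ is small and $L$ is close to $I$.

The conclusion above holds for every pair in a $C^2$ neighbourhood of $(\psi_*,\psi'_*)$. So $(\Psi\psi_*\Psi^{-1},\psi_*')$ has stable intersection. For large $T$ this pair lies in the prescribed neighbourhood of $(\psi,\psi')$. ∎

## 8. Proofs of the corollaries

*Proof of Corollary B.* Having a stable translation is an open condition. For any $t\in K-K'$, Theorem A applied to $K$ and $K'+t$ makes $t$ stable after a small perturbation. This proves the first assertion.

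For a rational open ball $U$, consider the pairs for which either $K-K'$ misses $\overline U$, or the concentric doubled ball contains a stable translation. This set is open, and it is dense by the same argument. Intersecting over all $U$ proves the second assertion.

The third follows from $\overline{\dim}_B(K-K')\le s(\psi)+s(\psi')$. ∎

*Proof of Corollary C.* We may assume $s(\psi)>0$. Given $\eta>0$, choose $s'<d$ with
$$d-s(\psi)<s'<d-s(\psi)+\eta.$$
In a chart, take a corner Cantor set $K'$ generated by $2^d$ homotheties of ratio $2^{-d/s'}$, placed so that it meets $K$. It is a repeller of singularity dimension $s'$.

Theorem A gives a nearby pair $(\psi_1,\psi_1')$ with stable intersection. By continuity of $s$, we may assume that $\overline{\dim}_BK_1'<d-s(\psi)+\eta$.

For every $\tilde\psi$ near $\psi_1$, the continuation $\tilde K$ meets all small translates of $K_1'$. So a subset of $\tilde K\times K_1'$ has a Lipschitz image with interior in $\mathbb R^d$. Hence
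$$d\le\dim_H(\tilde K\times K_1')\le\dim_H\tilde K+\overline{\dim}_BK_1'.$$

Using continuity of $s$ again, the inequality $\dim_H\tilde K>s(\tilde\psi)-2\eta$ holds on an open dense set. Intersect these sets over $\eta=1/n$, and use $\overline{\dim}_B\tilde K\le s(\tilde\psi)$. ∎

## References

[A] M. Asaoka, Stable intersection of Cantor sets in higher dimension and robust homoclinic tangency of the largest codimension, *Trans. Amer. Math. Soc.* 375 (2022), 873–908.

[AMZ] H. Araújo, C. G. Moreira, A. Zamudio Espinosa, Stable intersections of regular conformal Cantor sets with large Hausdorff dimensions, arXiv:2102.07283.

[BDE] R. Balka, U. B. Darji, M. Elekes, Hausdorff and packing dimension of fibers and graphs of prevalent continuous maps, arXiv:1408.2176.

[BK] M. Brin, A. Katok, On local entropy, in *Geometric Dynamics*, Lecture Notes in Math. 1007, Springer, 1983.

[CPZ] Y. Cao, Y. Pesin, Y. Zhao, Dimension estimates for non-conformal repellers and continuity of sub-additive topological pressure, *Geom. Funct. Anal.* 29 (2019); arXiv:1906.07323.

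[FS] D.-J. Feng, K. Simon, Dimension estimates for $C^1$ iterated function systems and repellers. Part I, *Ergodic Theory Dynam. Systems* 43 (2023); arXiv:2007.15320.

[JPS] T. Jordan, M. Pollicott, K. Simon, Hausdorff dimension for randomly perturbed self affine attractors, *Comm. Math. Phys.* 270 (2007), 519–544.

[KH] A. Katok, B. Hasselblatt, *Introduction to the Modern Theory of Dynamical Systems*, with a supplement by A. Katok and L. Mendoza, Cambridge University Press, 1995.

[LPTX] J. Li, W. Pan, Y. Tong, D. Xu, Dimensions of surface repellers and attractors of non-linear planar IFSs, arXiv:2608.30744.

[MS] C. G. Moreira, W. Silva, On the geometry of horseshoes in higher dimensions, preprint, 2012.

[MY] C. G. Moreira, J.-C. Yoccoz, Stable intersections of regular Cantor sets with large Hausdorff dimensions, *Ann. of Math.* 154 (2001), 45–96.

[NZ] M. Nassiri, M. Zareh Bidaki, Cantor sets in higher dimension I: Criterion for stable intersections, arXiv:2502.02906.
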